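# A Proof of Quiet Planting at Every Density via Spatial Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spatial coupling allows a local procedure to reach a threshold that belongs to the uncoupled system. For random constraint satisfaction problems, this suggests using coupling to construct optimal solutions of the uncoupled ensemble. The usual way to obtain an instance with a known solution is to plant one, but ordinary planting stops imitating the random ensemble at the condensation threshold.

In this paper, we show that a window-coupled form of planting works at every density. For each $\epsilon>0$, a polynomial-time algorithm outputs an instance $G$ on $n$ variables together with an assignment $\sigma$. The law of $G$ is within $o(1)$ of the uniform ensemble in total variation, and $\sigma$ is within $\epsilon n$ of optimal for $G$. The result covers $k$-SAT, independent sets, colorings, cuts, and parity constraints of even arity, with no assumption on the degree or on replica symmetry breaking. Consequently, if any of these problems is hard to approximate on random instances, at any density, then one-way functions exist.

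## I. Introduction

Under belief propagation, spatially coupled codes [1] reach the optimal threshold of the ensemble from which they are built [2]. Yedla, Jian, Nguyen, and Pfister [3] traced this threshold saturation to a short argument. A coupled profile is smooth over a window of width $w$, so shifting it by one position incurs a second-order error of only $O(1/w)$.

The construction also applies to random constraint satisfaction. Coupling preserves the ground-state energy of $k$-SAT and coloring [4], and coupled ensembles have been used to prove statements about uncoupled ones [5], [6]. These arguments carry a number from the chain back to the original ensemble. They do not carry back a solution.

The standard way to get a random instance with a solution is *planting*: choose the assignment first, and then choose clauses that favor it. Planting is *quiet* if the instance still looks uniformly random. Quiet planting is used to study solution spaces [7], to generate hard benchmarks [8], and to build one-way functions [9]. For symmetric models such as coloring, ordinary planting is quiet up to the condensation threshold and no further [10], [11].

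Beyond condensation, second moments over clusters reach the optimum when the degree or arity is large [12]. For general parameters, the optimum is described by the Mézard–Parisi formula [13]. Its upper bound is due to [14], [15], and matching lower bounds were proved recently in [16], [17]. These results identify the optimal value. We know of no earlier way, in this generality, to produce a random instance together with an assignment that nearly attains it.

In this paper, we give a polynomial-time algorithm that does so (Theorem 1). The instance it outputs is uncoupled and statistically indistinguishable from a uniform one. The proof also shows that, for these models, the second-moment method is always sharp once a suitable finite set of auxiliary labels is attached to the clauses.

Our method couples the *levels* of the Mézard–Parisi hierarchy over a window, and it rests on an information-theoretic version of the shift argument in [3]. Reading the levels as time steps is an idea from incremental message passing [18]. Coupling makes the hierarchy causal around each variable, and causality bounds the second moment directly. The formula for the optimal value, which we recover along the way, is not claimed as new.

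## II. A Proof of Quiet Planting

In this section, we recall the potential whose infimum is the optimal value, couple its levels to obtain a local rule, and plant that rule. We write $D(\cdot\|\cdot)$ for relative entropy and $\|P-P'\|$ for total variation. The letter $C$ denotes constants that do not depend on $n$.

### A. Single-System Potential

**Definition 1.** A *system* consists of an alphabet $\Omega$ of size $q$, an arity $k\ge2$, a density $\alpha>0$, a field $h:\Omega\to\mathbb R$, and a random function $\theta:\Omega^k\to\mathbb R$ drawn from a finite list. All numerical data are rational.

An instance $G$ has $n$ variables and $M=\lfloor\alpha n\rfloor$ clauses. In the *uniform ensemble* $P_0$, the clauses are independent. Clause $a$ has a copy $\theta_a$ of $\theta$, and each of its $k$ slots holds an independent uniform variable. The objective is
$$H_G(\sigma)=\sum_v h(\sigma_v)+\sum_a\theta_a(\sigma_{\partial a}).$$
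The system is *admissible* if, for every $\beta>0$, one can write $e^{\beta\theta}=z(1-\varphi)$ with $z=z(\theta)>0$ constant and $|\varphi|<1$, so that
$$\pi\mapsto \mathbb E\sum_{x_1,\dots,x_k\in\Omega^t}\pi(x_1)\cdots\pi(x_k)\prod_{l=1}^t\varphi(x_1^l,\dots,x_k^l)\tag{1}$$
is convex on probability vectors $\pi$ over $\Omega^t$ for every $t\geq1$. This is the usual convexity hypothesis of the interpolation method.

**Definition 2.** Let $R$ be a probability measure, let $\mathcal G_0\subset\dots\subset\mathcal G_r$ be a filtration ending in the full $\sigma$-field, and let $f$ be bounded. Set $X_r=f$ and
$$X_{j-1}=\frac rj\log\mathbb E_R\big[e^{(j/r)X_j}\,\big|\,\mathcal G_{j-1}\big].\tag{2}$$
The *value* of $f$ is $T(f)=\mathbb E_RX_0$. The *tilt* $R^f$ has density $\exp\sum_j(j/r)(X_j-X_{j-1})$. We write $K_j(P)$ for $D(P\|R)$ restricted to $\mathcal G_j$.

**Lemma 1.** Suppose that $\sup f-\inf f\le B$.

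1. On $\mathcal G_j$, the log-density of $R^f$ lies in $[-jB/r,jB/r]$, and $K_j(R^f)\le (jB/r)^2/2$.
2. Let $\lambda_j=r/(j(j+1))$ for $j<r$ and $\lambda_r=1$. Then $T(f)=\max_P\{\mathbb E_Pf-\sum_j\lambda_jK_j(P)\}$, over laws $P$ that agree with $R$ on $\mathcal G_0$. The maximum is attained at $R^f$.
3. We have $(R^f)^g=R^{f+g}$, and $T(f+g)-T(f)$ is the value of $g$ under $R^f$.

*Proof.* The log-density on $\mathcal G_j$ equals $\frac1r\sum_{l<j}(X_j-X_l)$. This and Hoeffding's lemma give 1. The Gibbs variational principle gives $\mathbb E_P(X_j-X_{j-1})\le(r/j)(K_j(P)-K_{j-1}(P))$, with equality for $R^f$. Summing over $j$ gives 2. For 3, the difference between the recursions for $f+g$ and $f$ satisfies (2) under $R^f$. ∎

The next two estimates are uniform in $r$ and in the size of the underlying space.

**Lemma 2.** Suppose that $\mathcal G_j\subset\mathcal G'_{j+s}$ and $\mathcal G'_j\subset\mathcal G_{j+s}$ for all $j$, where an index above $r$ stands for $r$. Let $|f|,|f'|\le B$ and $\delta=s/r+\mathbb E_R|f-f'|$. Then the tilt by $f$ along $\mathcal G$ and the tilt by $f'$ along $\mathcal G'$ are within $C_B\sqrt\delta$ in total variation.

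*Proof.* Call the two tilts $P,P'$ and the two values $T,T'$, and put $b=s/r$. By Lemma 1, enlarging a filtration lowers the value. So $T'(f)$ is at least the value $T^\circ(f)$ along $(\mathcal G_{j+s})$. The latter is computed by (2) along $\mathcal G$, with $j/r$ replaced by $m_j=(j/r-b)_+$. A zero parameter means conditional expectation. Call this recursion $X_j^\circ$.

Add a constant so that $0\le f\le2B$, and let $\psi(x)=b^{-1}\log(1+bx)$. For $x\ge0$, the quantity $e^{(m_j+b)\psi(x)}$ is a concave function of $e^{m_jx}$, and it is linear in $x$ if $m_j=0$. Since $j/r\le m_j+b$, Jensen's inequality shows that one step of (2) maps $\psi(X^\circ_j)$ to at most $\psi(X^\circ_{j-1})$. Thus $T(\psi(f))\le T^\circ(f)$. As $\psi(f)\ge f-2bB^2$, we get $T(f)\le T'(f)+2bB^2$.

Lemma 1 also gives $T'(f)-T'(f')\le e^{2B}\mathbb E_R|f-f'|$. By symmetry, $|T(f)-T'(f')|\le C_B\delta$. The same holds after adding $\lambda g$ to both functions, where $|g|\le1$ and $0\le\lambda\le1$. Hence
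$$\lambda\mathbb E_Pg\le T(f+\lambda g)-T(f)\le\log\mathbb E_{P'}e^{\lambda g}+C_B\delta\le\lambda\mathbb E_{P'}g+\tfrac12\lambda^2+C_B\delta .$$
We may assume $\delta\le1$ and take $\lambda=\sqrt\delta$. ∎

Now fix any finite filtration that starts with the trivial $\sigma$-field and ends with the full one. For $p\ge0$, let $p_t$ be its conditional expectations under $R$. The *chain-rule terms* of $p$ are $J_t(p)=\mathbb E_R[p_t\log(p_t/p_{t-1})]$, and we put $J_I=\sum_{t\in I}J_t$.

**Lemma 3** (cf. [19])**.** Let $p,p'\le e^B$ be probability densities at total variation distance $x$. For every $I$,
$$|J_I(p)-J_I(p')|\le Bx+2h_2(x),$$
where $h_2$ is the binary entropy.

*Proof.* Each $J_t$ is nonnegative and subadditive, and their sum is $\mathrm{Ent}(p)=\mathbb Ep\log p-\mathbb Ep\log\mathbb Ep$. Write $p=c+e$ with $c=\min(p,p')$. Then $\mathrm{Ent}(c)+\mathrm{Ent}(e)\le \mathrm{Ent}(p)+h_2(x)$. Subadditivity for $I$ and for its complement gives
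$$-h_2(x)\le J_I(p)-J_I(c)\le \mathrm{Ent}(e)\le Bx+h_2(x).$$
The same bounds hold for $p'$. ∎

**Definition 3.** A *message* is a Markov chain $S_1,\dots,S_r$ on finite sets, with $S_r\in\Omega$. We call $S_j$ its symbol of *level* $j$ and write $\mu$ for its law. Fix $\beta>0$.

- A *clause* carries $k$ independent messages $S^1,\dots,S^k$, and $\mathcal G_j$ reveals the levels up to $j$. Let $Q$ be the tilt of $\mu^{\otimes k}$ by $\beta\theta(S^1_r,\dots,S_r^k)$.
- A *star* consists of a uniform spin $\sigma$ and a list $\Delta$ of $\mathrm{Poisson}(k\alpha)$ clauses. Each clause has its own $\theta$ and a uniform slot $\ell$ occupied by $\sigma$. Its other slots carry independent messages, whose symbols are called *inputs*. Here $\mathcal G_0$ reveals $\Delta$, $\mathcal G_j$ adds the levels up to $j$, and $\mathcal G_r$ adds $\sigma$. Let $f_\star$ be $\beta h(\sigma)$ plus the sum of $\beta\theta$ over the list, evaluated at $\sigma$ and the last symbols. Let $P$ be the tilt by $f_\star$, taken conditionally on $\Delta$.

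The *potential* and its *optimal value* are
$$U(\mu;\beta)=\log q+T(f_\star)-\alpha(k-1)\,\mathbb E\,T(\beta\theta),\qquad e^*=\inf_{\beta,r,\mu}U(\mu;\beta)/\beta .$$

**Lemma 4** (cf. [14], [15])**.** An admissible system satisfies $\mathbb E\max_\sigma H_G(\sigma)\le ne^*+O(\sqrt n)$.

*Proof.* Making the number of clauses Poisson costs $O(\sqrt n)$. Multiply the parameters $j/r$ in (2) by $1-\delta$. By [15, Prop. 2], there are random weights $(v_\gamma)_{\gamma\in\mathbb N^r}$, summing to one, with the following property. Grow finitely many independent messages along the tree with leaves $\mathbb N^r$, with siblings conditionally independent. Then $\mathbb E\log\sum_\gamma v_\gamma e^{F(\gamma)}=T(F)$ for every bounded function $F$ of the messages on the path to $\gamma$. Call an independent copy of $\gamma\mapsto S_r(\gamma)$ a *cavity spin*.

For $y\in[0,1]$, take the field and three Poisson families of clauses:

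- mean $y\alpha n$, on $k$ uniform variables;
- mean $(1-y)k\alpha n$, on one uniform variable in a uniform slot and $k-1$ fresh cavity spins;
- mean $y(k-1)\alpha n$, on $k$ fresh cavity spins.

Let $H_y$ be the total objective and $\phi(y)=\mathbb E\log\sum_{\gamma,\sigma}v_\gamma e^{\beta H_y(\sigma,\gamma)}$, with Gibbs average $\langle\cdot\rangle$. A uniform variable and a cavity spin are both random functions of $(\sigma,\gamma)$. Call their laws $\pi_1$ and $\pi_0$.

For a law $\pi$ of such functions, let $\Gamma(\pi)=\mathbb E\log\langle e^{\beta\theta(\xi_1,\dots,\xi_k)}\rangle$ with $\xi_i$ i.i.d. from $\pi$. Expanding $\log(1-\langle\varphi\rangle)$ in replicas and using (1) shows that $\Gamma$ is concave. Differentiating the Poisson means gives
$$\phi'(y)=\alpha n\,\mathbb E\big[\Gamma(\pi_1)-\Gamma(\pi_0)-\Gamma'(\pi_0)(\pi_1-\pi_0)\big]\le0 .$$
As $\delta\to0$, we have $\phi(0)\to n(\log q+T(f_\star))$ and
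$$\phi(1)\to\mathbb E\log\sum_\sigma e^{\beta H_G(\sigma)}+\alpha(k-1)n\,\mathbb ET(\beta\theta).$$
Hence $\beta\,\mathbb E\max H_G\le nU(\mu;\beta)$ in the Poisson model. ∎

### B. Coupled System

We now couple the levels over a window of width $w$ and set $r=w^2$. In this subsection, $B=2\beta\max|\theta|$, and $o(1)$ refers to $w\to\infty$ with the system and $\beta$ fixed.

**Definition 4.** Give each clause independent uniform *offsets* $u_1,\dots,u_k\in\{0,\dots,w-1\}$. Its *kind* is $\kappa=(\theta,u)$, with law $\nu$. Its *transcript* consists of the $kr$ symbols $S^i_j$, listed in lexicographic order of $(j+u_i,i)$.

In a star, a clause has a *mark* $(\kappa,\ell)$, and $S^i_j$ has *time* $j+u_i-u_\ell$. The symbols of slot $\ell$ are called *outputs*.

**Definition 5.** Let a law $Q_\kappa$ on transcripts be given for each kind. A *rule* is a randomized procedure that, given a list of marks, generates a spin $\sigma$ and all transcripts in order of time and then slot. Its law must be symmetric in the list.

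- It is *causal* if every input, conditionally on everything generated earlier, has the law that $Q_\kappa$ assigns to it given the past of its own clause.
- It is *balanced* if, whenever a mark $(\kappa,\ell)$ is added to a Poisson list, the transcript of that clause has law $Q_\kappa$.

**Example 1.** Consider independent sets at mean degree $2\alpha$. Ignoring ties, the offsets orient each edge at random. Let a vertex join when none of its in-neighbors has joined, and let each in-neighbor report joining with probability $x$. This rule is causal, and it is balanced when $x=e^{-\alpha x}$. For large $\alpha$, the density $x\sim(\log\alpha)/\alpha$ is twice that of the greedy algorithm.

**Remark 1.** On a coupled chain, $u_i$ is the position of the $i$-th variable relative to its clause, and a variable at position $p$ speaks at times $p+1,\dots,p+r$. In the uncoupled graph, the offsets do not cancel around cycles, so there is no global order. We will need only the order within each star.

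We often use the Poisson identity
$$\mathbb E\sum_{a\in\Delta}F(a,\Delta\setminus a)=k\alpha\,\mathbb EF(a,\Delta),\tag{3}$$
where, on the right, $a$ is an independent mark. A superscript $+$ refers to the star with list $\Delta\cup\{a\}$.

**Lemma 5.** There are a message law $\mu$ and an $r$-step randomized encoder $O=(O_1,\dots,O_r)$ of the star with the following properties under $P$. Let $\mathcal H_j$ reveal the list, the inputs of time less than $j$, the coins of the first $j$ steps, and, if $j=r$, the spin. Then:

1. $O_j$ is $\mathcal H_j$-measurable and $O$ has law $\mu$.
2. Given $\mathcal H_j$, the rest of $O$ is the chain $\mu$ started from $O_j$.
3. $P(O_r\ne\sigma)\le2/r$.

*Proof.* Let $\delta=r^{-2}$ and $A_r=\Omega$. For $j<r$, let $A_j$ be a finite $\delta$-net, in total variation, of the distributions on $A_{j+1}$. Consider the messages in which $S_1$ has a law $\mu_1$ on $A_1$ and $S_{j+1}$ is drawn from the distribution $S_j$.

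Put $\tilde O_r=\sigma$. For $j=r-1,\dots,1$, let $p_j$ be the conditional law of $\tilde O_{j+1}$ given $\mathcal H_j$. Using a fresh coin, choose $\tilde O_j=x\in A_j$ with probability proportional to $(2\delta-\|p_j-x\|)_+$.

The density of $P$ is positive and continuous in $\mu_1$. By backward induction, $p_j$ is continuous in $\mu_1$ for each history. By dominated convergence over $\Delta$, so is the law of $\tilde O_1$. Brouwer's theorem gives a $\mu_1$ equal to this law.

Set $O_1=\tilde O_1$. Obtain $O_{j+1}$ from $\tilde O_{j+1}$ through a maximal coupling of the distributions $p_j$ and $O_j$. Then $O_{j+1}$ has law $O_j$ given $\mathcal H_j$, which proves 1 and 2. The sequences $O$ and $\tilde O$ first separate at a given step with probability at most $2\delta$, which proves 3. ∎

Fix this $\mu$, and let $Q_\kappa$ be the clause tilt $Q$, which does not depend on the offsets. Define the outputs on clause $a$ by applying the encoder, with separate coins, to the star with $a$ deleted. In this way, $P$ becomes a law on spins and complete transcripts.

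For an added mark $a$, let $Y$ be the rest of the star together with the coins for the outputs $O$ on $a$. From now on, $\mathcal H_j$ refers to $Y$. Let $R^+=P\otimes\mu^{\otimes(k-1)}$ be the reference law of $Y$ and the inputs of $a$. Let $\hat P$ have density $dQ/d\mu^{\otimes k}$, evaluated at the transcript of $a$, with respect to $R^+$. Under $\hat P$, that transcript has law $Q$. Let $\pi$ be its law under $P^+$.

**Lemma 6.** Uniformly in the mark, $\|P^+-\hat P\|=o(1)$ and $D(\pi\|Q)=o(1)$.

*Proof.* By Lemma 1, $P^+$ is the tilt of $R^+$ along $\mathcal G$ by $\beta\theta$, with $\sigma$ in slot $\ell$. We may place the coins of step $j$ in $\mathcal G_j$ without changing this tilt.

For $0<j<r$, let $\mathcal G'_j$ reveal $\mathcal H_j$ and the inputs of $a$ up to level $j$. Let $\mathcal G_0'$ be trivial and $\mathcal G_r'$ be full. By Lemma 5, $\hat P$ is the tilt along $\mathcal G'$ by $\beta\theta$, with $O_r$ in slot $\ell$.

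Times and levels differ by less than $w$, so Lemma 2 applies with $s=w$. The bound on relative entropy follows because $\pi$ and $Q$ both have densities in $[e^{-B},e^B]$ with respect to $\mu^{\otimes k}$. ∎

Let $V$ be the following causal rule. Each input is drawn from $Q$ given the past of its clause. Just before time $r$, the spin is drawn from $P$ given the past of the star. The outputs come from the encoders. The next lemma is the shift argument.

**Lemma 7.** $D(P\|V)=o(1)$.

*Proof.* By the chain rule and (3), $D(P\|V)$ is $k\alpha$ times the mean, over $a$, of
$$\sum_{\text{inputs }S\text{ of }a}\mathbb E_{P^+}D\big(P^+(S\mid\text{past of star})\,\big\|\,Q(S\mid\text{past of }a)\big).\tag{4}$$
The coins of the other encoders are independent of all inputs under $P^+$, so they may be ignored. For an input of time $t$, enlarge the past of the star to $\mathcal H_{t+1}$ together with the earlier inputs of $a$. Here $\mathcal H_j$ means $\mathcal H_1$ for $j<1$ and all of $Y$ for $j>r$. By convexity, this can only increase (4).

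Let $J^\star$ be the sum of the chain-rule terms of these inputs, relative to $R^+$, with the enlarged past. Let $J$ be the corresponding sum relative to $\mu^{\otimes k}$, with only the past of $a$. By Lemmas 3 and 6, (4) is at most
$$J^\star(P^+)-J(\pi)+D(\pi\|Q)=J^\star(\hat P)-J(Q)+o(1).$$

Let $\Phi(x)$ be $J(Q)$ computed with $u_\ell$ replaced by the integer $x$. Under $\hat P$, an input of time $t\ge0$ depends on $\mathcal H_{t+1}$ only through the outputs of level at most $t+1$. All these outputs precede the input once $u_\ell$ is lowered by two. The inputs of negative time have level below $w$ and depend on $\mathcal H_1$ only through $O_1$. Together they contribute at most $K_w(Q)=o(1)$. Therefore,
$$J^\star(\hat P)-J(Q)\le\Phi(u_\ell-2)-\Phi(u_\ell)+o(1).$$
Since $0\le\Phi\le B$ and $u_\ell$ is uniform on the window, the mean of this difference telescopes to at most $2B/w$. ∎

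**Lemma 8.** $U(\mu;\beta)\le\log q+\beta\big(\mathbb E_Ph(\sigma)+\alpha\,\mathbb E_Q\theta\big)+o(1)$.

*Proof.* Write $K_j^\star=K_j(P)$ and $K_j^c=\mathbb EK_j(Q)$. Let $3w<j<r$. An input of level at most $j-2w$ has time at most $j-w$. Everything generated by that time, apart from independent coins, is $\mathcal G_j$-measurable.

In the chain rule for $K_j^\star$, keep only the terms of these inputs, and condition each only on the past of its clause. Apply (3), and replace $\pi$ by $Q$ using Lemmas 3 and 6. Each slot is an input slot for $k-1$ of the $k$ choices of $\ell$. Thus, up to $o(1)$, $K_j^\star$ is at least $\alpha(k-1)$ times the mean sum of the chain-rule terms of $Q$ of level at most $j-2w$. These terms include an initial segment of the transcript that contains all levels up to $j-3w$. So, uniformly in $j$,
$$K_j^\star\ge\alpha(k-1)K^c_{j-3w}-o(1).$$
Keeping all inputs gives $K_r^\star\ge\alpha(k-1)K_r^c-o(1)$ in the same way.

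Fix $\zeta>0$. For $\zeta r\le j<r-3w$, we have $\lambda_{j+3w}\ge(1-o(1))\lambda_j$. Also, $\sum_{j\ge\zeta r}\lambda_j\le1/\zeta$. By Lemma 1, $\lambda_jK_j^c\le B^2/(2r)$ for $j<r$, so the other levels below $r$ contribute at most $(\zeta+o(1))B^2/2$. As $\zeta$ is arbitrary,
$$\sum_j\lambda_jK_j^\star\ge\alpha(k-1)\sum_j\lambda_jK_j^c-o(1).$$
Finally, (3) and Lemmas 5 and 6 give $\mathbb E_Pf_\star=\beta\,\mathbb E_Ph+k\alpha\beta\,\mathbb E_Q\theta+o(1)$. Substitute these relations into $U$, using part 2 of Lemma 1. ∎

The rule $V$ is only approximately balanced. The second moment is sensitive to small errors, so we repair $V$ exactly. Call a star *plain* if its transcripts are drawn independently from the laws $Q_\kappa$.

**Lemma 9.** For every system and $\epsilon>0$, there are a width $w$, laws $Q_\kappa$, and a causal, balanced rule such that:

1. $\mathbb Eh(\sigma)+\alpha\,\mathbb E_Q\theta\ge e^*-\epsilon$.
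2. The expected number of clauses in a star whose last output differs from $\sigma$ is at most $\epsilon$.
3. With a fixed positive probability, independent of the list, the star is plain.

The rule is specified by a finite table of rational functions of $e^{-k\alpha}$.

*Proof.* We choose, in this order, $\beta$ large, $\eta>0$ small, $d_0$ large, and $w$ large.

Lemma 7, Pinsker's inequality, and Cauchy–Schwarz in (3) give $\mathbb E_a\|P^+-V^+\|=o(1)$. Hence, on average over $a$, the transcript under $V^+$ is within $o(1)$ of $Q$, and its last output equals $\sigma$ with probability $1-o(1)$. Also, $\mathbb E_Vh=\mathbb E_Ph+o(1)$.

For lists of at most $d_0$ marks, $V$ and $Q$ involve finitely many probabilities. Round them to rationals, preserving supports and causality, finely enough to keep these estimates. Let $\rho$ be the subprobability law of the transcript under $V^+$, restricted to such lists.

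Run $V$ in the background, and call its transcripts *virtual*. If the list has at most $d_0$ marks, each clause starts *live* with probability $1-\eta$. All other clauses start dead, and longer lists receive an arbitrary spin. While a clause is live, its actual transcript is its virtual one.

For a prefix ending with the $j$-th output, put $\Lambda_j=\rho(\text{prefix})/Q(\text{prefix})$. A live clause dies at the first $j$ for which its virtual prefix satisfies
$$(1-\eta)\Lambda_j>1.\tag{5}$$
For any prefix, let $W_j=(1-\eta)\Lambda_j$ if (5) fails at all steps up to $j$, and let $W_j=0$ otherwise. Thus $0\le W_j\le1$.

From its death onward, including the step at which it dies, a clause draws each actual output from the conditional law of $Q$ reweighted by $1-W_j$, evaluated on the actual transcript. Its actual and virtual inputs are drawn separately from $Q$, given their respective pasts. This rule is causal.

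The background process still has law $V$. So the probability of being live after output $j$ with a given prefix is $W_jQ(\text{prefix})$. Suppose, by induction, that the prefix before output $j$ has law $Q$. Given that prefix, the clause stays live and sends $x$ with probability $W_jQ(x)$. The remaining probability is spread in proportion to $(1-W_j)Q(x)$. The output therefore has conditional law $Q(x)$, and the rule is balanced.

Let $A$ be the set of transcripts on which (5) ever holds. Summing over the first prefixes at which it holds gives $Q(A)\le(1-\eta)\rho(A)$. Hence $\rho(A)\le(\rho(A)-Q(A))/\eta$, whose mean over $a$ is $o(1)$. So a clause is dead at the end with mean probability at most $\eta+\Pr(|\Delta|\ge d_0)+o(1)$.

Finally, make the star plain with probability $\eta$. This preserves causality and balance, and proves 3. The bound on dead clauses and (3) prove 2. Lemma 8 and $U/\beta\ge e^*$ prove 1. ∎

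### C. Planted System

Fix the rule of Lemma 9. A *label* is a pair $\tau=(\kappa,s)$, where $s$ is a transcript, whose probability $Q(\tau)=\nu(\kappa)Q_\kappa(s)$ is positive. Choose integers $M_\tau=MQ(\tau)+O(1)$ that sum to $M$.

**Definition 6.** Draw $n$ independent stars from the rule, and call the entries of their lists *half-edges*. Let $\mathcal E$ be the event that, for every $\tau$ and $\ell$, exactly $M_\tau$ half-edges have label $\tau$ and slot $\ell$. Repeat until $\mathcal E$ occurs.

List $M$ clauses, $M_\tau$ of them with label $\tau$, in uniformly random order. For each $(\tau,\ell)$, match the half-edges uniformly to the corresponding slots. Forgetting offsets and transcripts leaves the *planted pair* $(G,\sigma)$. Let $L$ be the density of the law of $G$ with respect to $P_0$.

**Lemma 10.** We have $\Pr(\mathcal E)\ge n^{-C}$ and $\mathbb E_{P_0}L^2\le n^C$. Except with exponentially small probability, $H_G(\sigma)\ge n(e^*-C_0\epsilon)$, where $C_0$ depends only on the system.

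*Proof.* By balance, each star has on average $\alpha Q(\tau)$ half-edges of type $(\tau,\ell)$. With probability at least $1/2$, the number of plain stars and all the counts from the other stars are within $C\sqrt n$ of their means. Given these, the counts from plain stars are independent Poisson variables, and each takes the required value with probability at least $1/(C\sqrt n)$. This bounds $\Pr(\mathcal E)$.

The last symbols of the transcripts give total clause value $\alpha n\,\mathbb E_Q\theta+O(1)$. Chernoff bounds control $\sum_vh(\sigma_v)$ and the number of half-edges whose last output differs from their spin. These bounds survive conditioning on $\mathcal E$, which proves the claim about $H_G(\sigma)$.

For the second moment, reveal the offsets as part of $G$, since this can only increase $\mathbb EL^2$. Let $P_v(s)$ be the probability that the rule produces the transcripts $s$ on the half-edges of $v$, given their marks. Counting the $d_v!$ orderings of each list shows that the planted probability of $(G,s)$, divided by $P_0(G)$, is
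$$\frac{e^{-k\alpha n}(\alpha n)^{kM}\prod_a\nu(\kappa_a)^{k-1}\prod_vP_v(s)}{\Pr(\mathcal E)\,M!\,\prod_\tau (M_\tau!)^{k-1}}$$
when $s$ has the prescribed label counts, and zero otherwise. Use $x!\ge(x/e)^x$, $e^{-\alpha n}(\alpha n)^M\le(M/e)^M$, and $\prod_\tau(M_\tau/M)^{M_\tau}\ge\prod_\tau Q(\tau)^{M_\tau}$. Summing over $s$ gives $L\le Z/\Pr(\mathcal E)$, where
$$Z(G)=\sum_s\prod_vP_v(s)\prod_aQ_{\kappa_a}(s_a)^{-(k-1)} .$$

Condition on the kinds of the clauses and on the marks at every variable. Let $M_\kappa$ clauses have kind $\kappa$. Under $P_0$, the half-edges with each mark are matched uniformly to their slots.

Run the rule twice, independently, at every variable. Each half-edge then carries a pair of transcripts $x=(s,s')$. Write $Q_\kappa^2(x)=Q_\kappa(s)Q_\kappa(s')$. Then $Z^2$ is the expectation of $\prod_aQ^2_{\kappa_a}(x_a)^{-(k-1)}$ on the event that the $k$ half-edges of each clause carry the same pair.

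This requires an array $N=(N_{\kappa,x})$ such that, for every $\ell$, exactly $N_{\kappa,x}$ half-edges of mark $(\kappa,\ell)$ carry $x$. Call this event $\mathcal E_N$, and put $\hat Q_\kappa(x)=N_{\kappa,x}/M_\kappa$. On $\mathcal E_N$, the matching is compatible with probability
$$\prod_\kappa\Big(\frac{\prod_xN_{\kappa,x}!}{M_\kappa!}\Big)^{k-1}\le n^C\prod_{\kappa,x}\hat Q_\kappa(x)^{(k-1)N_{\kappa,x}} .$$
The conditional second moment is therefore at most
$$n^C\sum_N\Pr(\mathcal E_N)\,\Xi_N,\qquad \Xi_N=\prod_{\kappa,x}\Big(\frac{\hat Q_\kappa(x)}{Q^2_\kappa(x)}\Big)^{(k-1)N_{\kappa,x}}.\tag{6}$$

Fix $N$, and run the two copies side by side. For each pair of inputs, form the ratio of its conditional probabilities under $\hat Q_\kappa$ and $Q_\kappa^2$, given the past of its half-edge. Take the ratio to be zero if that past is impossible under $\hat Q_\kappa$. By causality, the running product of these ratios is a nonnegative supermartingale starting at one.

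On $\mathcal E_N$, its final value is exactly $\Xi_N$, because each slot is an input slot for the other $k-1$. Hence $\Pr(\mathcal E_N)\Xi_N\le1$. There are polynomially many arrays $N$, so (6) is at most $n^C$. ∎

To pass from a polynomial second moment to total variation, we add a little noise and then reject. For $S\subset\{1,\dots,M\}$, let $L^S$ be the conditional expectation of $L$, under $P_0$, given the clauses in $S$.

**Lemma 11.** Fix $c>0$ and $d=O(\log n)$. Outside a set of instances that is recognizable in polynomial time and has $P_0$-probability $O(n^{-c})$, the sums $\sum_{|S|=s}L^S(G)$ for $s\le d$ can be computed in polynomial time to exponentially small error.

*Proof.* A *pattern* is an isomorphism class of sets of clauses, where isomorphisms preserve slots and clause functions. By symmetry, $L^S$ depends only on the pattern of $S$.

There are at most $C^s(ks)^{2g}$ connected patterns with $s$ clauses and $g$ independent cycles: specify a spanning tree and $g$ further identifications. Each has at most $\alpha^sn^{1-g}$ copies in expectation. Hence there is a constant $g_0$ such that, except with probability $O(n^{-c})$, the connected sets of at most $d$ clauses are polynomially many and each has at most $g_0$ independent cycles. We enumerate these sets, and we give up if either condition fails.

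Call a pattern *tame* if it has at most $d$ clauses and each component has at most $g_0$ independent cycles. There are $e^{O(d)}=n^{O(1)}$ tame patterns. They have bounded treewidth, so isomorphism can be tested in polynomial time [20].

The enumeration gives the number $N_F$ of copies of each connected pattern $F$. If $F$ is the disjoint union of a connected $F_1$ and a pattern $F_2$, then
$$N_{F_1}N_{F_2}=\sum_{F'}c_{F'}N_{F'} .$$
Here $c_{F'}$ counts the ways to cover $F'$ by a copy of $F_1$ and a copy of $F_2$, and it is found by trying at most $3^d$ pairs of subsets. We have $c_F>0$. Every other contributing $F'$ is tame and has fewer components than $F$. So all the $N_F$ follow by induction.

It remains to compute $L^S$ for one tame pattern. Sum over the $e^{O(d)}$ ways to label its clauses. By Definition 6, the probability that they receive specified variables is an explicit factor times the expectation, on $\mathcal E$, of a product of falling factorials of the label counts at those variables. The stars are independent. This expectation is therefore one coefficient in a product of $n$ generating polynomials, in a fixed number of indeterminates, truncated at degree $M$. The same computation gives $\Pr(\mathcal E)$. ∎

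We can now state the main result. It says that one can draw an essentially uniform instance and, at the same time, an essentially optimal assignment for it.

**Theorem 1.** Consider any system, and fix $\epsilon,c>0$. There is a randomized algorithm, running in time polynomial in $n$, whose output $(G,\sigma)$ satisfies
$$\|\mathrm{law}(G)-P_0\|=O(n^{-c}),\qquad \Pr\big(H_G(\sigma)\ge n(e^*-\epsilon)\big)=1-O(n^{-c}).$$
If the system is admissible, then, with probability $1-O(n^{-c})$,
$$H_G(\sigma)\ge\max_{\sigma'}H_G(\sigma')-2\epsilon n .$$

*Proof.* Apply Lemmas 9 and 10 with a small rational $\delta>0$ in place of $\epsilon$, and draw a planted pair. Redraw each clause from the uniform ensemble, independently with probability $\delta$. Except with exponentially small probability, this lowers $H_G(\sigma)$ by $O(\delta n)$. We choose $\delta$ so that the total loss is at most $\epsilon n$. Let $L'$ be the new density of $G$, and take all norms under $P_0$.

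Reverse hypercontractivity [21] states that, for this resampling operator on any product space, $\|L'\|_{p'}\ge\|L\|_p$ whenever $p'<p<1$ and $(1-p)/(1-p')\ge1-\delta$. Take $p=\delta/2$ and $p'=-\delta/2$. Lemma 10 and the Paley–Zygmund inequality give $\|L\|_p\ge n^{-C}$. By Markov's inequality, there is an $x=n^{-C'}$ such that
$$P_0(L'<2x)\le n^{-c}.\tag{7}$$

Let $L_S=\sum_{S'\subset S}(-1)^{|S\setminus S'|}L^{S'}$ be the orthogonal components of $L$. Then $L'=\sum_S(1-\delta)^{|S|}L_S$. Let $L''$ be this sum restricted to $|S|\le d$. For a suitable $d=O(\log n)$,
$$\|L'-L''\|_2\le(1-\delta)^d\|L\|_2\le xn^{-c}.\tag{8}$$
Moreover, $L''$ is an explicit linear combination of the sums in Lemma 11.

Reject the pair if $G$ lies in the exceptional set of Lemma 11. Otherwise, accept it with probability $x/\max(L''(G),x)$. Accepted instances have subprobability density $xg$, where $g=L'/\max(L'',x)$ off the exceptional set and $g=0$ on it. By (7) and (8),
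$$\|g-1\|_1\le\|L'-L''\|_1/x+P_0(L''<x)+O(n^{-c})=O(n^{-c}).$$
So a trial is accepted with probability at least $x/2$, and the accepted instance is within $O(n^{-c})$ of $P_0$. Conditioning on acceptance keeps the probability of a poor $\sigma$ exponentially small.

Both rejection loops may be stopped after polynomially many trials, and all arithmetic may be done with polynomially many bits. These changes have an exponentially small effect on the output law.

For an admissible system, Lemma 4 and the bounded-differences inequality give $\max H_G\le n(e^*+\epsilon)$, except with exponentially small $P_0$-probability. This proves the last claim. ∎

**Remark 2.** Admissibility is used only to show that $e^*$ cannot be exceeded. For admissible systems, the theorem gives $\frac1n\mathbb E\max H_G\to e^*$, which is the zero-temperature form of the formula established for the models in [16], [17]. For each $\epsilon$, Lemma 10 also gives a second-moment proof of the lower bound $e^*-\epsilon$ with a finite set of labels.

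## III. Applications

In this section, we verify admissibility for standard problems and derive a consequence for average-case complexity. We write $b=1-e^{-\beta}$.

### A. Satisfiability and Parity Constraints

For $k$-SAT, take $h=0$ and $\theta(\sigma)=-\mathbf 1\{\sigma=J\}$, with $J$ uniform on $\{0,1\}^k$. With $\varphi=b\mathbf 1\{\sigma=J\}$, expression (1) equals
$$b^t\Big(\frac{\pi(0,\dots,0)+\pi(1,\dots,1)}2\Big)^k,$$
which is convex for every $k$.

For parity constraints, take $\Omega=\{\pm1\}$ and $\theta=J\sigma_1\cdots\sigma_k$, with $J$ a uniform sign. With $\varphi=-\theta\tanh\beta$, expression (1) vanishes for odd $t$. For even $t$, it equals $\tanh^t(\beta)\big(\sum_x\pi(x)x^1\cdots x^t\big)^k$, which is convex for even $k$. This system is also the encoding problem for Poisson low-density generator-matrix source codes.

**Corollary 1.** For every $k\ge2$, $\alpha>0$, and $\epsilon>0$, one can sample in polynomial time a $k$-SAT formula within $o(1)$ of uniform, together with an assignment that, with high probability, satisfies within $\epsilon n$ of the maximum number of clauses. Throughout the satisfiable phase, the assignment therefore violates at most $\epsilon n$ clauses. The first statement also holds for parity constraints of even arity.

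### B. Independent Sets, Colorings, and Cuts

Let $k=2$. For $q$-colorings and maximum $q$-cuts, take $h=0$ and $\theta=-\mathbf 1\{\sigma_1=\sigma_2\}$. Then (1) equals $b^t\sum_x\pi(x)^2$.

For independent sets, take $\Omega=\{0,1\}$, $h(\sigma)=\sigma$, and $\theta=-\sigma_1\sigma_2$. Then (1) equals $b^t\pi(1,\dots,1)^2$. Deleting one endpoint of each occupied edge turns $\sigma$ into an independent set of size at least $H_G(\sigma)$.

Both systems are admissible. The graph is simple with probability bounded away from zero, so one more rejection step gives the Erdős–Rényi model.

**Corollary 2.** For every $\alpha,\epsilon>0$, one can sample in polynomial time a graph within $o(1)$ of $G(n,\lfloor\alpha n\rfloor)$, together with an independent set whose size is, with high probability, within $\epsilon n$ of the maximum. The same holds for maximum $q$-cuts, for every $q\ge2$.

### C. One-Way Functions

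A hard random search problem does not automatically give a one-way function, because one must also be able to generate solved instances. Theorem 1 supplies this step, as planting does for cliques in [9].

**Corollary 3.** Fix an admissible system and $\epsilon,c>0$. Suppose that, for all large $n$, every randomized polynomial-time algorithm fails with probability at least $n^{-c}$ to find $\sigma$ with $H_G(\sigma)\ge n(e^*-\epsilon)$ on input $G\sim P_0$. Then one-way functions exist.

*Proof.* Use Theorem 1 with accuracy $\epsilon/2$ and exponent $c+1$. Fix a rational $e$ between $e^*-\epsilon$ and $e^*-\epsilon/2$. Map the random bits of the sampler to $G$ if $H_G(\sigma)\ge ne$, and to a failure symbol otherwise. The image is within $O(n^{-c-1})$ of $P_0$, and every preimage of an instance yields an assignment of value at least $ne$. An inverter that failed with probability below $n^{-c}/2$ would therefore contradict the hypothesis. The map is thus weakly one-way, and weak one-way functions imply one-way functions [22]. ∎

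## IV. Conclusions

Coupling the levels of the Mézard–Parisi hierarchy over a window produces a causal local rule, and every causal, balanced rule can be planted quietly in the uncoupled ensemble. This yields essentially uniform instances with near-optimal assignments at every density, including the condensed and unsatisfiable phases.

The algorithm generates solved instances and does not solve a given one. Its table and the degree of its running time grow very rapidly as $\epsilon\to0$. We have not shown that exactly satisfying assignments can be planted up to the $k$-SAT threshold, nor that the planted value is optimal for systems that are not admissible.
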